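\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\bb}[1]{\boldsymbol{\beta_{#1}}}

\begin{document}
\title{Knotted 3-balls of order two in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many independent elements of order two in the group of knotted $3$-balls in $S^4$. They come from barbell diffeomorphisms that generate a copy of $\bigoplus^\infty\Z/2$ in both the smooth and the topological mapping class group of $S^1\times B^3$. In particular, the Budney--Gabai invariant $W_3$ is not complete. As applications, we obtain Brunnian links of $3$-balls of order two with any number of components, and show that the mapping class group of a closed oriented hyperbolic $4$-manifold is not virtually torsion-free. Our main tool is a new invariant that detects the Hopf class $\nu\in\pi_3^s$.
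\end{abstract}

\maketitle

\section{Introduction}

Budney and Gabai \cite{BG21} discovered that the unknotted $2$-sphere in $S^4$ bounds infinitely many non-isotopic $3$-balls. Their examples underlie the splitting spheres of Tatsuoka \cite{Tat25} and the Brunnian links of $3$-balls of Kim, Nahm and Tatsuoka \cite{KNT26}. They are detected by the invariant $W_3$, a homomorphism to a rational vector space. In this paper we show that there is knotting which no such invariant can see. We first recall the group on which $W_3$ is defined.

\begin{defn}[The group of spanning $3$-balls]
Identify the exterior of the unknotted $2$-sphere $K\subset S^4$ with $S^1\times B^3$, and let $B_{std}$ be the spanning ball that meets it in $\mathrm{pt}\times B^3$. By \cite{BG21}, the assignment $\varphi\mapsto\varphi(B_{std})$ identifies the abelian group
\[
\pi_0\Diff_\partial(S^1\times B^3)/\pi_0\Diff_\partial(B^4)
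\]
with the set of $3$-balls spanning $K$, up to isotopy rel.\ $K$. The \emph{order} of a spanning ball is its order in this group.
\end{defn}

For each integer $k\ne0$ we define a barbell diffeomorphism $\bb{k}$ of $S^1\times B^3$ (Definition~\ref{def:beta}). Its bar runs $k$ times around the circle, forms the Borromean rings with the two cuffs, and runs back. Our main result is the following.

\begin{thm}\label{thm:main}
The diffeomorphisms $\bb{1},\bb{3},\bb{5},\dots$ form a basis of a subgroup $\mathcal A\cong\bigoplus^\infty\Z/2$ of $\pi_0\Diff_\partial(S^1\times B^3)$. This subgroup injects into $\pi_0\Homeo_\partial(S^1\times B^3)$ and into the group of spanning $3$-balls. In particular, there are infinitely many knotted $3$-balls of order two in $S^4$, and $W_3$ vanishes on all of them.
\end{thm}

To our knowledge, no nontrivial torsion element of $\pi_0\Diff_\partial(S^1\times B^3)$, and no knotted $3$-ball with $W_3=0$, was known before.

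We give two applications. Let $K=K_1\sqcup\dots\sqcup K_n$ be the trivial $2$-link and $B=B_1\sqcup\dots\sqcup B_n$ its standard spanning balls. Following \cite{KNT26}, another system of disjoint spanning balls is \emph{Brunnian} if it is not isotopic to $B$ rel.\ $K$, but becomes so once any one ball and its boundary are forgotten.

\begin{thm}\label{thm:brunnian}
For every $n\geq2$ there is a subgroup $\bigoplus^\infty\Z/2$ of the group of isotopy classes of diffeomorphisms of $S^4$ rel.\ $K$, whose nontrivial elements carry $B$ to pairwise non-isotopic Brunnian links of $3$-balls.
\end{thm}

\begin{thm}\label{thm:hyperbolic}
Let $N$ be a closed oriented hyperbolic $4$-manifold. Then $\pi_0\Diff(N)$ contains a subgroup $\bigoplus^\infty\Z/2$ of classes homotopic to the identity, which injects into $\pi_0\Homeo(N)$. Hence neither group is virtually torsion-free. No nontrivial element of this subgroup is represented by a homeomorphism of finite order.
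\end{thm}

Here is the idea of the proof of Theorem~\ref{thm:main}. A symmetry of the barbell shows that $\bb{k}$ has order at most two, and cyclic covers reduce the rest to the nontriviality of $\bb{1}$. Let $t$ be the deck transformation of the universal cover $\R^4$ of $S^1\times\R^3$. We deform the Gauss map $(x,y)\mapsto (y-x)/|y-x|$ to its pullback under $\bb{1}$, and record the \emph{bigons}: pairs $(x,y)$ at which the deformed map assigns one fixed direction to both $(x,y)$ and $(y,tx)$. The bigons form a framed $3$-manifold. If $\bb{1}$ were isotopic to the identity, its class in $\pi_3^s=\Z/24$ would be even (Corollary~\ref{cor:obstruction}). We show that it is odd (Proposition~\ref{prop:odd}). The odd class arises as the Hopf construction on quaternion multiplication.

\begin{rem}[Earlier work]
Subgroups of infinite rank were found in $\pi_0\Diff_\partial(S^1\times B^3)$ by Budney--Gabai \cite{BG21} and Watanabe \cite{Wat20}, and in $\pi_0\Homeo_\partial(S^1\times B^3)$ by Budney--Gabai \cite{BG25}. For extensions to other manifolds and to links, see \cite{LXZ25,LXZ26,Niu26a,Niu26b}. In dimensions at least six, $2$-torsion in the mapping class groups of solid tori comes from the pseudo-isotopy theory of Hatcher and Wagoner \cite{HW73}. Four-dimensional versions of that theory have been applied to other manifolds by Singh and Igusa \cite{Sin25,Igu21}. We do not use it.

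Our examples are modelled on Watanabe's theta graph surgeries in which two edges carry the same label. His invariant is antisymmetric in the labels, so it vanishes on these. Upper bounds of two on the order of related diffeomorphisms of $S^4$ are due to Gay--Hartman \cite{GH25} and Kosanovi\'c \cite{Kos25}. Comparing a point with its deck translates to obtain topological invariants is an idea of \cite{BG25}. The way we localize the computation in Section~\ref{sec:computation} goes back to Kuperberg--Thurston \cite{KT99} and Lescop \cite{Les04}.
\end{rem}

\begin{rem}[What is left open]
We do not decide whether $\bb{k}$ is trivial for even $k$. Our invariant is topological, so it also says nothing about the image of $\bb{k}$ in $\pi_0\Diff(S^4)$.
\end{rem}

\subsection{Organization}
Section~\ref{sec:barbells} defines the diffeomorphisms $\bb{k}$ and bounds their order. Section~\ref{sec:bigons} constructs the invariant, and Section~\ref{sec:computation} evaluates it on $\bb{1}$. Section~\ref{sec:proofs} deduces the three theorems.

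\subsection{Conventions}
Manifolds are oriented unless they arise as bigon loci or as quotients by the involution $\sigma$ below. Cohomology has integer coefficients unless stated otherwise. We regard $S^3$ as the group of unit quaternions, with base point $1$. A map $F$ to $S^3$ has a class $[F]\in H^3$, and $[F_1F_2]=[F_1]+[F_2]$. The \emph{support} of $F$ is the closure of $\{F\neq1\}$.

We use the following facts about the stable stems \cite{Tod62}. The groups $\pi_1^s$ and $\pi_2^s$ have order two and are generated by $\eta$ and $\eta^2$. The group $\pi_3^s=\Z/24$ is generated by the Hopf map $\nu$, and $\eta^3=12\nu$. An element of $\pi_3^s$ is \emph{even} if it lies in $2\pi_3^s$, and \emph{odd} otherwise. The odd elements are those detected by $Sq^4$. The image of $\pi_6(S^3)\to\pi_3^s$ consists of even elements.

\section{Barbell diffeomorphisms}\label{sec:barbells}

A \emph{barbell} in a $4$-manifold consists of two disjoint oriented $2$-spheres with trivial normal bundle, the \emph{cuffs}, and an oriented arc from one to the other, the \emph{bar}. A regular neighborhood of a barbell is the exterior of two arcs in $B^4$. Spinning one arc around the other and extending the isotopy gives a diffeomorphism of this neighborhood rel.\ boundary, the \emph{barbell diffeomorphism}. We write it in boldface. The following facts are in \cite[Section 5]{BG21}; see also \cite[Section 2]{KNT26} and \cite[Section 2]{BG25}.

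\begin{lem}\label{lem:barbell}
The isotopy class of a barbell diffeomorphism depends only on the isotopy class of the barbell. It is inverted when the bar or one cuff is reversed. It is trivial if a cuff bounds a $3$-ball whose interior misses the barbell.
\end{lem}

\subsection{The barbells $\beta_k$}
Let $R$ and $S$ be two parallel round $2$-spheres in a small ball in $S^1\times B^3$. They bound disjoint flat $3$-balls. A generic arc from $R$ to $S$ spells a word in letters $r,s,t$, which record its signed crossings with these two balls and with a ball $\mathrm{pt}\times B^3$ disjoint from them. Arcs that spell the same element of the free group are homotopic in the complement of the cuffs, and hence isotopic.

\begin{defn}\label{def:beta}
For $k\neq0$, let $\beta_k$ be the barbell with cuffs $R$ and $S$ whose bar, running from $R$ to $S$, spells
\[
t^k\,rsr^{-1}s^{-1}\,t^{-k}.
\]
\end{defn}

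\begin{lem}\label{lem:order}
The square of $\bb{k}$ is smoothly isotopic to the identity rel.\ boundary.
\end{lem}

\begin{proof}
An isotopy supported in the small ball exchanges $R$ and $S$ by translations, together with the flat balls that they bound. It takes $\beta_k$ to a barbell whose bar runs from $S$ to $R$ and spells $t^ksrs^{-1}r^{-1}t^{-k}$. This is the inverse of the word in Definition~\ref{def:beta}. So $\beta_k$ is isotopic to itself with the bar reversed, and Lemma~\ref{lem:barbell} applies.
\end{proof}

Lifting to the $m$-fold cyclic cover, with the lift that fixes the boundary, defines an endomorphism of $\pi_0\Diff_\partial(S^1\times B^3)$ and of $\pi_0\Homeo_\partial(S^1\times B^3)$.

\begin{lem}\label{lem:cover}
The lift of $\bb{k}$ to the $m$-fold cover is smoothly isotopic to the identity if $m\nmid k$, and to $\bb{1}^{\,m}$ if $m=k$.
\end{lem}

\begin{proof}
The lift is the product of the diffeomorphisms of the $m$ lifted barbells. If $m=k$, each of these barbells is a copy of $\beta_1$. If $m\nmid k$, each lifted bar links only the cuffs of a different lift. It therefore spells the trivial word relative to its own cuffs, and its diffeomorphism is trivial by Lemma~\ref{lem:barbell}.
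\end{proof}

\subsection{A second description of $\bb{1}$}\label{subsec:model}
In $B^3$, take an unknotted properly embedded arc $J$ and two interior points $p,q\notin J$, with small disjoint tubular neighborhoods. The ball $D=B^3\times[0,1]$ contains three tubes
\[
N_\ell=N(J)\times[0,1],\qquad N_R=N(p)\times[0,1],\qquad N_S=N(q)\times[0,1].
\]
Let $U$ be the closure of their complement. Their meridians are a circle $\ell$ and two $2$-spheres $R$ and $S$, which we call the \emph{leaves}. Then $U$ is a regular neighborhood of a spine consisting of the leaves and a tripod that joins them to a point $c$. In particular $U\simeq S^1\vee S^2\vee S^2$.

Put $Y=B^3\setminus(N(J)\cup N(p))\simeq S^1\vee S^2$. Choose a smooth map $\gamma\colon[0,1]^2\to \Int Y$, equal to $q$ near the boundary of the square, which represents the Whitehead product $\ell\cdot R-R\in\pi_2(Y,q)$. Take $N(q)$ small. Isotopy extension gives a level-preserving isotopy $g_\theta$ of $D$ rel.\ boundary, with $g_0=\mathrm{id}$, which fixes $N_\ell\cup N_R$ and translates $N(q)\times\{v\}$ by $\gamma(\theta,v)-q$. We may assume that
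\[
\tau:=g_1
\]
is supported in $\Int U$.

The same construction applies to any element of $\pi_2(Y,q)$ and is a homomorphism. For the elements $R$ and $\ell\cdot R$ it is arc-spinning. Hence $\tau$ is the quotient of two barbell diffeomorphisms with cuffs $R$ and $S$. One bar follows the tripod, and the other also makes a detour around $\ell$.

Now let $\R^4$ have basis $e_0,\dots,e_3$, let $t(x)=x+e_0$, and put $M=\R^4/t=S^1\times\R^3$. Thus $S^1\times B^3\subset M$ has universal cover $\R\times B^3$. We call the coordinate $x_0$ the \emph{height}.

Embed the spine of $U$ in $\Int(S^1\times B^3)$ as follows, writing $R_k,S_k,\ell_k,c_k$ for the $t^k$-translates of one lift. The spheres $R_0,S_0$ are lifts of the cuffs of $\beta_1$, at heights within $1/20$ of $0$. The circle $\ell_0$ lies at heights within $1/20$ of $1$, and represents the commutator of the meridians of $R_1$ and $S_1$. The point $c_0$ has height $1/2$. The legs of the tripod are monotone in height and cross none of the flat balls bounded by the cuffs.

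Taken alone, the lifted spine is isotopic in $\R^4$ to the spine in $D$. So there is an embedding of $D$ in $\R^4$ that takes $U$ to a thin regular neighborhood $U_0$ of the lifted spine. Let $W_0$ be a slightly larger regular neighborhood, whose translates $W_k$ are disjoint and which has heights in $(-1/20,21/20)$. Write $U_k=t^kU_0$. All linking numbers between leaves vanish.

Let $\varphi$ be the diffeomorphism of $S^1\times B^3$ given by $\tau$ on the image of $U_0$. Of the two barbells above, the first spells the trivial word and the second, for a suitable orientation of $\ell_0$, is $\beta_1$ up to the orientations of the cuffs. By Lemmas~\ref{lem:barbell} and~\ref{lem:order}, $\varphi$ is isotopic to $\bb{1}$.

\section{Gauss maps and bigons}\label{sec:bigons}

Let $C=\{(x,y)\in\R^4\times\R^4:x\neq y\}$, and let $Q$ be the quotient of $\R^4\times\R^4$ by the diagonal action of $t$. Fix a smooth degree one map $\kappa$ from the unit sphere of $\R^4$ to $S^3$. We require that $\kappa$ is supported within angle $10^{-3}$ of $e_1$, and that $-1$ is a regular value with one preimage. Put
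\[
G(x,y)=\kappa\Big(\frac{y-x}{|y-x|}\Big).
\]

\begin{defn}
A \emph{Gauss map} is a continuous $t$-invariant map $f\colon C\to S^3$ such that $|f-G|\to0$ at infinity in $Q$. In a family of Gauss maps over a compact space, we require joint continuity and uniform convergence. A Gauss map is \emph{clean} if $f(x,tx)=1$ for all $x$.
\end{defn}

Extend a homeomorphism $\psi$ of $S^1\times B^3$ rel.\ boundary by the identity to $M$. It has a lift $\widetilde\psi$ which is the identity outside $\R\times B^3$. This lift commutes with $t$ and moves points a bounded distance. It follows that
\[
f^\psi:=f\circ(\widetilde\psi\times\widetilde\psi)
\]
is a Gauss map if $f$ is, and is clean if $f$ is. An isotopy of $\psi$ gives a path of Gauss maps. Note that $G$ is clean.

The map $\sigma(x,y)=(y,tx)$ satisfies $\sigma^2=t$ and induces a free involution of $Q$. The quotient $Q/\sigma$ is homotopy equivalent to a circle. Let $\Lambda$ be its nontrivial real line bundle.

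\begin{defn}
The \emph{bigon locus} of a Gauss map $f$ is
\[
L_f=\{(x,y)\in Q: f(x,y)=f(y,tx)=-1\}/\sigma .
\]
The bigon locus of a family is the union of those of its members, inside the product of the parameter space and $Q/\sigma$.
\end{defn}

If $G(x,y)\neq1$ then $(y-x)\cdot e_1>0$. This cannot hold for both $(x,y)$ and $(y,tx)$, because $e_0\cdot e_1=0$. Hence $L_G$ is empty, and so is $L_{G^\psi}$. For the same reason, the bigon locus of any family avoids a neighborhood of infinity in $Q$. For a clean family it also stays away from $\{y=x\}$ and $\{y=tx\}$, and so it is compact.

The map $(f,f\circ\sigma)$ to $S^3\times S^3$ intertwines $\sigma$ with the exchange of factors. Since $\sigma$ acts freely, we can perturb this map equivariantly to be smooth and transverse to $(-1,-1)$. We always do so. The tangent bundle of $Q/\sigma$ is $\R^4\otimes(\R\oplus\Lambda)$, and the bigon locus has normal bundle $\R^3\otimes(\R\oplus\Lambda)$. So, over a framed parameter space, the tangent bundle of the bigon locus is stably identified with $\Lambda$.

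Let $\Omega_j$ be the bordism group of closed $j$-manifolds with a map to $Q/\sigma$ and a stable identification of the tangent bundle with the pullback of $\Lambda$. A loop of clean Gauss maps has a well-defined \emph{bigon class} in $\Omega_3$. So does a path of clean Gauss maps whose endpoints have empty bigon locus.

The monodromy of $\Lambda$ reverses framings, so the Wang sequence reads
\begin{equation}\label{eq:wang}
0\to\pi_j^s/2\to\Omega_j\to\ker(2\colon\pi^s_{j-1}\to\pi^s_{j-1})\to0 .
\end{equation}
The first map is given by framed manifolds that lift to $\R^4\times\R^4$. Thus an element of $\pi_3^s$ is nonzero in $\Omega_3$ exactly when it is odd. Also, $\Omega_1$ is generated by $\eta$.

\begin{prop}\label{prop:loop}
Every loop of clean Gauss maps has bigon class zero.
\end{prop}

\begin{proof}
The formula $f(x,x+\lambda(y-x))$, for $1\le\lambda\le\infty$, deforms any family of Gauss maps to $G$. So the loop extends to a family $(f_z)_{z\in D^2}$ of Gauss maps, which need not be clean. Put
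\[
\alpha\colon D^2\times M\to S^3,\qquad \alpha(z,x)=f_z(x,tx).
\]
This map equals $1$ over $\partial D^2$ and tends to $1$ at infinity. Choose $\epsilon<1/2$ so small that $f_z(y,tx)\ne-1$ whenever $|y-x|\le\epsilon$ and either $z\in\partial D^2$ or $x$ lies outside some fixed compact subset of $M$.

Remove from $Q/\sigma$ the image of $\{|y-x|<\epsilon\}$. What remains has boundary $M\times S^3$, parametrized by $(x,x+\epsilon u)$. The part of the bigon locus of $(f_z)$ that remains is compact. It is a bordism from the bigon locus of the loop to the preimage of $(-1,-1)$ under
\[
(z,x,u)\longmapsto\big(f_z(x,x+\epsilon u),\ f_z(x+\epsilon u,tx)\big).
\]
Deform the second component to $\alpha(z,x)$ by letting $\epsilon\to0$. Deform the first to $\kappa(u)$ by translating both of its arguments by $\rho e_2$ and letting $\rho\to\infty$. By the choice of $\epsilon$, the preimage stays in a compact subset of $\Int D^2\times M\times S^3$ throughout. So the bigon class of the loop is, up to sign, the class of the framed submanifold $\alpha^{-1}(-1)\subset\Int D^2\times S^1\times\R^3$.

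The one-point compactification of $\Int D^2\times S^1\times\R^3$ is homotopy equivalent to $S^6\vee S^5$. Hence $\alpha^{-1}(-1)$ is framed bordant to a disjoint union $P\sqcup(P'\times S^1)$, where $P$ lies in a small ball and comes from $\pi_6(S^3)$, and $P'$ comes from $\pi_5(S^3)$. The class of $P$ is even, and so vanishes in $\Omega_3$. The class of $P'\times S^1$ lies in $\pi_2^s\cdot\Omega_1$, which is generated by $\eta^3=12\nu$, and so it vanishes too.
\end{proof}

\begin{cor}\label{cor:obstruction}
Suppose that some path of clean Gauss maps from $G$ to $G^\psi$ has nonzero bigon class. Then $\psi$ is nontrivial in $\pi_0\Homeo_\partial(S^1\times B^3)$.
\end{cor}

\begin{proof}
An isotopy $\psi_\theta$ from $\psi$ to the identity would close up the path by the clean Gauss maps $G^{\psi_\theta}$. These have empty bigon loci, so the resulting loop would contradict Proposition~\ref{prop:loop}.
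\end{proof}

\section{The bigon class of $\bb{1}$}\label{sec:computation}

In this section we construct a path of clean Gauss maps from $G$ to $G^\varphi$, where $\varphi$ is as in Section~\ref{subsec:model}, and show that its bigon class is nonzero. We begin with the lemma that converts the computation into one about cup products.

\subsection{A parity lemma}
Let $Z$ be a compact stably framed $9$-manifold, and let $A,A'$ be subcomplexes with $A\cup A'=\partial Z$. Given maps $F\colon(Z,A)\to(S^3,1)$ and $F'\colon(Z,A')\to(S^3,1)$, the preimage of $(-1,-1)$ is a closed framed $3$-manifold. Its class is the stable composite
\[
S^9\longrightarrow Z/\partial Z\xrightarrow{\,F\wedge F'\,}S^6,
\]
where the first map is given by the framing. Let $\varepsilon(F,F')\in\pi_3^s/2=\Z/2$ be the parity of this class.

\begin{lem}\label{lem:parity}
The following hold, as do the statements with $F$ and $F'$ exchanged.
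\begin{enumerate}
\item $\varepsilon(F_1F_2,F')=\varepsilon(F_1,F')+\varepsilon(F_2,F')+\int_Z[F_1][F_2][F']\pmod 2$.
\item $\varepsilon(F,F')$ depends on $F$ only through $[F]\in H^3(Z,A)$.
\end{enumerate}
\end{lem}

\begin{proof}
Stably, $S^3\times S^3$ splits as $S^3\vee S^3\vee S^6$. Multiplication is the identity on the first two summands. On the third it is the Hopf construction, which is the Hopf map up to sign. So stably $F_1F_2=F_1+F_2\pm\nu\circ(F_1\wedge F_2)$, which gives (1).

By (1), statement (2) reduces to showing that $\varepsilon(F,F')=0$ when $[F]=0$. In that case $F$ lifts rel.\ $A$ to the $3$-connected cover $S^3\langle3\rangle$, and our class factors as
\[
S^9\to S^3\langle3\rangle\wedge S^3\to S^6 .
\]
The reduced integral homology of $S^3\langle3\rangle$ is $\Z/n$ in degree $2n$ and zero in odd degrees. So its mod $2$ homology vanishes in degrees $3$ and $6$, and both maps above are zero on mod $2$ homology. Their composite has Adams filtration at least two. It is therefore not detected by $Sq^4$, and is even.
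\end{proof}

\subsection{Separating the translates}
Call $\{|x_0-k|\le1/10\}\cap(\R\times B^3)$ the $k$-th \emph{slab}.

\begin{lem}\label{lem:static}
There is a path of clean Gauss maps with empty bigon loci from $G$ to a Gauss map $f$ with the following properties.
\begin{enumerate}
\item $f=1$ on $W_j\times W_k$ for all $j\ne k$.
\item If $x,x'\in\R\times B^3$, and both $(x,y)$ and $(y,x')$ lie in the support of $f$, then $|x_0-x'_0|<1/4$.
\end{enumerate}
\end{lem}

\begin{proof}
Two points of $\R\times B^3$ that form a pair in the support of $G$ differ in height by less than $1/100$. Hence $G=1$ on $W_j\times W_k$ if $|j-k|\ge2$. On $W_0\times W_1$, the map $G$ is supported where both points lie in the interior of the slab at height $1$.

The part of $W_0$ in this slab, modulo its bottom end, is homotopy equivalent to $S^1$. The part of $W_1$, modulo its top ends, is homotopy equivalent to $S^2\vee S^2$. So $G$ defines a map $S^3\vee S^3\to S^3$. Its degrees are the linking numbers of $\ell_0$ with $R_1$ and $S_1$, which vanish. Thus $G|_{W_0\times W_1}$ is null-homotopic by a homotopy supported in the slab. The same holds on $W_1\times W_0$. Extend these homotopies using a cutoff function, and then $t$-invariantly.

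This gives a path from $G$ to a map $f$ satisfying (1). It changes only pairs of points lying in a common slab, so it is clean. We check (2) for every map in the path. If both pairs lie in the support of $G$, then $x_1\le y_1\le x_1'$, and so $|x_0-x_0'|<1/100$. Otherwise $y$ lies in a slab, and each of $x,x'$ either lies in the same slab or has height within $1/100$ of $y_0$. This proves (2). Finally, a bigon would have to involve a pair that has been changed, so it would have $x\in\R\times B^3$. This contradicts (2) with $x'=tx$.
\end{proof}

\subsection{Undoing one lift}
We identify $U$ with $U_0$ and $D$ with its image in $\R^4$, and extend $g_\theta$ and $\tau$ by the identity.

\begin{lem}\label{lem:H}
There is a homotopy $H_\theta\colon C\to C$ from the identity to $\tau\times\tau$ which moves points a bounded distance and fixes every pair with neither point in $\Int U_0$.
\end{lem}

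\begin{proof}
Let $E=\R^4\setminus\Int U_0$. It is the union of the three tubes and the closure of $\R^4\setminus D$. The homotopy $g_\theta\times g_\theta$ restricts to a loop of maps $C\cap(E\times E)\to C$. We contract this loop.

The Whitehead product $\gamma$ is null-homotopic both in $B^3\setminus N(J)$ and in $B^3\setminus N(p)$. Choose null-homotopies $\gamma^1_\rho$ and $\gamma^2_\rho$ in the interiors of these two spaces, equal to $q$ near the boundary of the square. Interpolate linearly to get null-homotopies $\gamma^u_\rho$ in $\Int B^3$ for $1\le u\le2$. (We take $N(q)$ small enough for these as well.) Let $e^u_{\rho,\theta}\colon E\to\R^4$ translate $N(q)\times\{v\}$ by $\gamma^u_\rho(\theta,v)-q$ and fix everything outside $N_S$.

Choose a continuous function $u\colon E\to[1,2]$ which is $1$ outside $N_R$, and is $2$ on $N_R$ except near its two ends, at levels where $N_S$ does not move. Then
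\[
(x,y)\longmapsto\big(e^u_{\rho,\theta}(x),\,e^u_{\rho,\theta}(y)\big),\qquad u=\max(u(x),u(y)),
\]
takes values in $C$. Indeed, a collision could only occur between a point of $N_S$ and a point of $N_\ell$ or $N_R$. In the first case $u=1$, and in the second $u=2$, so there is none. This is the required contraction.

Now apply the homotopy extension property to deform $g_\theta\times g_\theta$, rel.\ $\theta=0,1$, to a homotopy that is stationary on $C\cap(E\times E)$. The retraction used for this can be chosen to move points of $C$ by less than $1$, so the displacement stays bounded.
\end{proof}

Let $T$ be the closed $5$-manifold obtained from two copies of $[0,1]\times U$ by gluing their boundaries. We use the identity on $\{0\}\times U\cup[0,1]\times\partial U$, and glue $(1,x)$ in the first copy to $(1,\tau x)$ in the second. We regard $U$ as a subspace of the second copy, onto which that copy deformation retracts.

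Put $X_0=\R^4\setminus\Int W_0$. Let $f_\theta$ be any homotopy from $f$ to $f\circ(\tau\times\tau)$ that is stationary on pairs with neither point in $\Int U_0$, for example $f\circ H_\theta$. It defines a map
\begin{equation}\label{eq:F}
F\colon T\times X_0\to S^3,
\end{equation}
equal to $f_\theta(x,y)$ on the first copy and to $f(x,y)$ on the second.

\begin{lem}\label{lem:T}
The manifold $T$ has the following properties.
\begin{enumerate}
\item The standard framing of the first copy extends to a stable framing of $T$.
\item The map $H^j(T)\to H^j(U)$ is an isomorphism for $j\le2$. Let $\hat\ell,\hat R,\hat S$ be the classes dual to the leaves. There are maps $\psi_R,\psi_S\colon T\wedge S^1\to S^3$ representing the suspensions of $\hat R$ and $\hat S$. Moreover $\Sigma U$ is a homotopy retract of $\Sigma T$.
\item $\int_T\hat\ell\,\hat R\,\hat S=\pm1$.
\end{enumerate}
\end{lem}

\begin{proof}
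(1) Along $\partial U$, the derivative of $g_\theta$ in the coordinates of $D$ lies in a contractible group of shears. So $dg_\theta$ gives a null-homotopy of $d\tau$ rel.\ $\partial U$, which extends the framing over the second copy. Since $D$ is contractible, its coordinate framing is homotopic to that of $\R^4$.

(2) The map is injective because $H^j(T,U)\cong H_{5-j}(U)=0$ for $j\le2$. Let $m\subset X_0$ be a meridian of one of the leaves. The slant product of $[F]$ with $[m]$ restricts on $U$ to the linking number with $m$, which is dual to that leaf up to sign. This proves surjectivity. When $m$ is a circle, with base points $x_*\in T$ and $y_*\in m$, the map
\[
F(x,y)\,F(x,y_*)^{-1}\,F(x_*,y_*)\,F(x_*,y)^{-1}
\]
descends to $T\wedge m$. This gives $\psi_R$ and $\psi_S$. Let $\psi_\ell\colon T\to S^1$ represent $\hat\ell$. The sum of $\Sigma\psi_\ell$, $\psi_R$ and $\psi_S$ is a map $\Sigma T\to S^2\vee S^3\vee S^3$. Its restriction to $\Sigma U$ is a homology isomorphism, and hence a homotopy equivalence.

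(3) Using $g_\theta$, identify the first copy with the complement in $[0,1]^2\times Y$ of a tube around the graph of $\gamma$. The second copy is the complement of a tube around the graph of the constant map. Both copies project to $Y$. The projections agree on the common boundary except along the tube boundary $[0,1]^2\times S^2$, where, after a small homotopy, one is $\gamma$ and the other is constant. Insert a collar there, and map it to $Y\cup_\gamma e^3\simeq S^1\times S^2$ by the null-homotopy of $\gamma$ across the $3$-cell.

We obtain a map $T\to S^1\times S^2$. By (2), it pulls back the two generators to $\pm\hat\ell$ and $\pm\hat R$. The preimage of the center of the $3$-cell is a parallel copy of $S$. So $\hat\ell\,\hat R$ is Poincar\'e dual to $\pm[S]$, on which $\hat S$ is $\pm1$.
\end{proof}

\subsection{Undoing all lifts at once}

\begin{lem}\label{lem:path}
There is a path $f_\theta$ of clean Gauss maps from $f$ to $f^\varphi$ with the following properties.
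\begin{enumerate}
\item $f_\theta(x,y)=f(x,y)$ if neither $x$ nor $y$ lies in $\bigcup_k\Int U_k$.
\item $f_\theta=1$ on $W_j\times W_k$ for all $j\neq k$.
\item There is an $N$ such that, for $x\in U_0\cup U_1$ and $|y|\geq N$, we have $f_\theta(x,y)=1$ if $y_1\le0$, and $f_\theta(y,x)=1$ if $y_1\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $f^0_\theta=f\circ H_\theta$. We modify it so that it equals $1$ on $W_0\times W_k$ and on $W_k\times W_0$ for all $k\ne0$. The two cases are alike, so we treat the first. Since $H_\theta$ has bounded displacement, only finitely many $k$ need attention.

View \eqref{eq:F} as a map from $X_0$ to the topological group $\Map(T,S^3)$. It takes values in the identity component, as one sees by moving $y$ far away in the direction $-e_1$. Its restriction to $W_k\simeq S^1\vee S^2\vee S^2$ is null-homotopic, for the following reason. The leaves of $W_k$ are null-homologous in $X_0$, since all linking numbers vanish. The group $\pi_1X_0$ is free, so $H_2(X_0)$ is the quotient of $\pi_2X_0$ by the action of $\pi_1X_0$. Hence a map from $X_0$ to a topological group kills every null-homologous element of $\pi_1$ or $\pi_2$.

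By Lemma~\ref{lem:static}(1), $W_k$ is mapped into the subgroup $\mathcal Y$ of maps that equal $1$ on the second copy of $[0,1]\times U$. This subgroup is the fiber of the restriction map to that copy. Since $\Sigma U$ is a homotopy retract of $\Sigma T$, the restriction map is onto on $\pi_j$ for $j\ge1$. So $\mathcal Y\to\Map(T,S^3)$ is injective on $\pi_j$ for all $j\geq0$, and $W_k\to\mathcal Y$ is homotopic to the constant map $1$.

It therefore extends to a map $y\mapsto\xi_y$ from $\R^4$ to $\mathcal Y$ which is $1$ outside a small neighborhood of $W_k$. For $x\in U_0$, replace $f^0_\theta(x,y)$ by $\xi_y(\theta,x)^{-1}f^0_\theta(x,y)$. This changes nothing for $\theta=0,1$ or $x\in\partial U_0$, and it makes $f^0_\theta=1$ on $W_0\times W_k$.

After these modifications, let $f_\theta(x,y)=f^0_\theta(t^{-k}x,t^{-k}y)$ if $x$ or $y$ lies in $U_k$, and $f_\theta=f$ elsewhere. The prescriptions agree on $U_j\times U_k$ for $j\neq k$, where all of them equal $1$. This gives a $t$-invariant homotopy from $f$ to $f^\varphi$ satisfying (1) and (2), and these two properties imply that it is clean. Bounded displacement gives both the condition at infinity and (3).
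\end{proof}

Now follow the path of Lemma~\ref{lem:static} from $G$ to $f$, then $f_\theta$, and then the pullback under $\varphi$ of the first path in reverse. This is a path of clean Gauss maps from $G$ to $G^\varphi$. Only the middle part has any bigons.

\begin{prop}\label{prop:odd}
The bigon class of the path $f_\theta$ is the image of $\nu$ in $\Omega_3$, and is therefore nonzero.
\end{prop}

\begin{proof}
\emph{Step 1: the bigon locus as a framed manifold.}
Since $L_f$ is empty, every bigon of $f_\theta$ has a point in some $U_j$. If $x\in U_j$ and $y\in W_k$, then one of the pairs $(x,y)$ and $(y,tx)$ has its two points in different translates of $W_0$, so $(x,y)$ is not a bigon. Hence every bigon has a unique representative in $\R^4\times\R^4$ with $x\in U_0$, and for it $y\notin\bigcup_kW_k$ and $|y|<N$.

Take $N$ large and generic, and let $X$ be the closure of $\{|y|\le N\}\setminus\bigcup_kW_k$. Let $A\subset\partial X$ consist of the points in $\bigcup_{k\ne0}W_k$ and those in the hemisphere $\{|y|=N,\ y_1\le0\}$. Let $A'$ consist of the points in $\bigcup_{k\ne1}W_k$ and those in the opposite hemisphere. Then $A\cup A'=\partial X$. Define
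\[
F\colon T\times(X,A)\to(S^3,1),\qquad F'\colon T\times(X,A')\to(S^3,1)
\]
to be $f_\theta(x,y)$ and $f_\theta(y,tx)$ on the first copy of $[0,1]\times U$, and $f(x,y)$ and $f(y,tx)$ on the second. The point $(-1,-1)$ has no preimage over the second copy. So its preimage is the bigon locus, with the framing given by Lemma~\ref{lem:T}(1). By \eqref{eq:wang}, it suffices to show that $\varepsilon(F,F')=1$.

\emph{Step 2: convenient representatives.}
We have $H^0(X,A)=0$, and the groups $H^1(X,A)$ and $H^{j}(T)$ for $j\leq 2$ are torsion-free. The K\"unneth theorem and Lemma~\ref{lem:T}(2) give
\[
[F]=1\times a_c+\hat\ell\times a_\ell+\hat R\times a_R+\hat S\times a_S .
\]
The coefficients can be read off over $U$. Thus $a_c,a_\ell,a_R,a_S\in H^*(X,A)$ have degrees $3,2,1,1$, and are the slant products of the class of $f(x,y)$ with the cycles $c_0,\ell_0,R_0,S_0$ in the variable $x$.

We represent each term by a map to $S^3$. View $\psi_\ell$ as a map $T\to\ell_0$, and fix $*\in\ell_0$. Choose maps $\alpha_R,\alpha_S\colon(X,A)\to(S^1,*)$ representing $a_R,a_S$. Put
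\begin{align*}
F_c&=f(c_0,y), & F_\ell&=f(\psi_\ell(x),y)\,f(*,y)^{-1},\\
F_R&=\psi_R(x,\alpha_R(y)), & F_S&=\psi_S(x,\alpha_S(y)).
\end{align*}
The class $a_R$ is defined relative to the set of $y$ such that $f(x,y)=1$ for all $x\in R_0$. So we can choose $\alpha_R$ supported arbitrarily near the complement of that set, and likewise for $\alpha_S$.

In the same way, $f(y,x)$ and the cycles $c_1,\ell_1,R_1,S_1$ give classes $a'_c,a'_\ell,a'_R,a'_S$ in $H^*(X,A')$, maps $\alpha'_R,\alpha'_S$, and maps $F'_c,F'_\ell,F'_R,F'_S$. By Lemma~\ref{lem:parity}(2),
\[
\varepsilon(F,F')=\varepsilon(F_cF_\ell F_RF_S,\ F'_cF'_\ell F'_RF'_S).
\]
The cycles involved have the following heights, to within $1/20$:
\[
R_0,S_0:\ 0,\qquad c_0:\ \tfrac12,\qquad \ell_0,R_1,S_1:\ 1,\qquad c_1:\ \tfrac32,\qquad \ell_1:\ 2 .
\]
By Lemma~\ref{lem:static}(2), the support of an unprimed factor meets that of a primed factor only for the pairs $(F_\ell,F_R')$ and $(F_\ell,F'_S)$. Therefore, using Lemma~\ref{lem:parity}(1),
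\begin{align}
\varepsilon(F,F')&=\varepsilon(F_\ell,F'_RF'_S)\notag\\
&=\varepsilon(F_\ell,F'_R)+\varepsilon(F_\ell,F'_S)+\int_T\hat\ell\,\hat R\,\hat S\cdot\int_Xa_\ell\,a'_R\,a'_S .\label{eq:three}
\end{align}

\emph{Step 3: the first two terms vanish.}
The map $F_\ell$ factors through $\ell_0\wedge(X/A)$. So stably it is the smash product of $\psi_\ell\colon T\to S^1$ and a stable map $X/A\to S^2$. Likewise $F'_R$ is stably the smash product of a stable map $T\to S^2$ and $\alpha'_R\colon X/A'\to S^1$. Hence $F_\ell\wedge F'_R$ is the smash product of stable maps $T\to S^3$ and $X/\partial X\to S^3$. Its class in $\pi_3^s$ is the product of an element of $\pi_2^s$ and an element of $\pi_1^s$. This is a multiple of $\eta^3$, so it is even. The same applies to $F'_S$.

\emph{Step 4: the last term is odd.}
By Lemma~\ref{lem:T}(3), it remains to show that $\int_Xa_\ell\,a'_R\,a'_S=\pm1$. Put $X_1=\{|y|\le N\}\setminus\Int W_1$, and extend
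\[
\alpha'=(\alpha'_R,\alpha'_S)\colon X\to S^1\times S^1
\]
to $X_1$ by the constant map. On $H_1(X_1)$, it is given up to sign by the linking numbers with $R_1$ and $S_1$.

The class $a_\ell$ is Poincar\'e dual to a surface in $X$ with boundary on $\partial W_0$ and on the hemisphere $\{y_1\ge0\}$. The map $\alpha'$ is constant on this boundary, and our integral is its degree on the surface. Since $a_\ell$ is $\pm1$ on the meridian of $\ell_0$, the part of the boundary on $\partial W_0$ is homologous in $W_0$ to $\pm\ell_0$. Cap off the other part in the hemisphere, and extend inside $W_0$. This does not change the degree, and gives a $2$-chain in $X_1$ with boundary $\pm\ell_0$.

By Alexander duality, $H_2(X_1)$ is generated by the meridian sphere of $\ell_1$, on which $\alpha'$ has degree zero. So we may compute with any $2$-chain in $X_1$ bounded by $\ell_0$. Now $\ell_0$ is the commutator of the meridians of $R_1$ and $S_1$. It therefore bounds a mapped punctured torus in $X_1$ whose two generators are these meridians. On it, $\alpha'$ has degree $\pm1$.

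Thus \eqref{eq:three} gives $\varepsilon(F,F')=1$.
\end{proof}

Since $\varphi$ is isotopic to $\bb{1}$, Corollary~\ref{cor:obstruction} and Proposition~\ref{prop:odd} prove the following.

\begin{thm}\label{thm:beta1}
The diffeomorphism $\bb{1}$ is nontrivial in $\pi_0\Homeo_\partial(S^1\times B^3)$. \qed
\end{thm}

\section{Knotted balls, Brunnian links and hyperbolic manifolds}\label{sec:proofs}

\begin{prop}\label{prop:independent}
Let $k_1,\dots,k_m$ be nonzero integers, with $k_1$ positive and odd, and $|k_i|<k_1$ for $i>1$. Then $\psi=\bb{k_1}\cdots\bb{k_m}$ is nontrivial in $\pi_0\Homeo_\partial(S^1\times B^3)$. Moreover, $\psi(B_{std})$ is not isotopic to $B_{std}$ rel.\ $K$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:order} and~\ref{lem:cover}, the lift of $\psi$ to the $k_1$-fold cover is isotopic to $\bb{1}$. So $\psi$ is topologically nontrivial by Theorem~\ref{thm:beta1}. If $\psi(B_{std})$ were isotopic to $B_{std}$, then $\psi$ would lie in the image of $\pi_0\Diff_\partial(B^4)$. It would then be topologically trivial by the Alexander trick.
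\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $\pi_0\Diff_\partial(S^1\times B^3)$ is abelian, since any two classes have representatives with disjoint supports. Each $\bb{k}$ has order at most two by Lemma~\ref{lem:order}. Proposition~\ref{prop:independent} applies to every nonempty product of distinct $\bb{k}$ with $k$ positive and odd. Finally, $W_3$ is a homomorphism to a rational vector space, so it vanishes on $\mathcal A$.
\end{proof}

For links we use iterated branched covers, as in \cite[Section 4]{KNT26}. The commutators used there would produce our classes in cancelling pairs, so we use less symmetric words.

\begin{proof}[Proof of Theorem~\ref{thm:brunnian}]
Let $m_1,\dots,m_n$ be the free generators of $\pi_1(S^4\setminus K)$ dual to the balls $B_i$. Put
\[
w_1=m_1,\qquad w_j=w_{j-1}^{3}\,m_j\,w_{j-1}^{-1}\,m_j\,w_{j-1}^{-2}\,m_j^{-2}.
\]
Choose an embedding $\iota\colon S^1\times B^3\to S^4\setminus K$ whose core represents $w_n$. For $\psi\in\mathcal A$, let $\iota_*\psi$ be the extension of $\psi$ by the identity. This defines a homomorphism on $\mathcal A$.

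By induction, $w_n$ becomes trivial when any one $m_i$ is set equal to $1$. So once $K_i$ is forgotten, the image of $\iota$ can be isotoped into a $4$-ball that misses $B$. Hence every proper sublink of $\iota_*\psi(B)$ is trivial. It remains to show that $\iota_*\psi(B)$ is nontrivial when $\psi\neq1$. Applied to $\psi^{-1}\psi'$, this also shows that the links are pairwise non-isotopic and that $\iota_*$ is injective on $\mathcal A$.

The $3$-fold cyclic cover of $S^4$ branched along $K_n$ is again $S^4$, and the lifts of $B_n$ divide it into three sheets. Keep only the lifts of $K_1,\dots,K_{n-1}$ that lie in one chosen sheet. Any system of spanning balls for $K$ determines one for this trivial link: take the lifts of the first $n-1$ balls with these boundaries. Isotopies rel.\ $K$ lift, and the standard system goes to the standard system.

A circle representing $w_n^d$ lifts to three circles. In the complement of the components that we kept, they represent $w_{n-1}^{3d}$, $w_{n-1}^{-d}$ and $w_{n-1}^{-2d}$. A copy of $\psi$ supported near the circle lifts to the product of three copies supported near these.

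Repeating this $n-1$ times turns $\iota_*\psi(B)$ into a single ball spanning an unknot. This ball is obtained from $B_{std}$ by applying copies of $\psi$ along circles whose winding numbers $d$ run through all $3^{n-1}$ products of $n-1$ factors from $\{3,-1,-2\}$. A copy of $\beta_k$ along a circle of winding number $d$ is isotopic to $\beta_{dk}$, since it spells the same word.

Let $k$ be the largest index that occurs in $\psi$. Among all the resulting indices, the odd number $3^{n-1}k$ occurs once, and all others are smaller in absolute value. By Proposition~\ref{prop:independent} the ball is knotted, so $\iota_*\psi(B)$ is nontrivial.
\end{proof}

The passage to hyperbolic manifolds follows the argument of \cite{BG25}; see also \cite{Niu26b}.

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
Let $\iota\colon S^1\times B^3\to N$ be a tubular neighborhood of a shortest closed geodesic, which is embedded and primitive. Let $\widehat N$ be the cover of $N$ corresponding to this geodesic. Adding the quotient of the sphere at infinity, minus the two ends of the axis, compactifies $\widehat N$ to $S^1\times B^3$. An isotopy of $\widehat N$ that moves points along paths of bounded length extends by the identity to the boundary.

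Let $\psi\in\mathcal A$, and suppose that $\iota_*\psi$ is topologically isotopic to the identity. Lift the isotopy to $\mathbb H^4$, starting from the identity. It is equivariant and moves points a bounded distance, so it too descends to $\widehat N$ and extends by the identity to the boundary. Since $\pi_1N$ has trivial center, it ends at the lift of $\iota_*\psi$ that is supported in the preimage of the tube.

This preimage in $\widehat N$ consists of one copy of $S^1\times B^3$ and a locally finite family of copies of $\R\times B^3$. By Lemma~\ref{lem:cover}, $\psi$ becomes smoothly isotopic to the identity in some finite cyclic cover. Lifting that isotopy undoes $\psi$ on all the copies of $\R\times B^3$ simultaneously, along paths of uniformly bounded length. What remains is $\psi$ on the core. So $\psi$ is trivial in $\pi_0\Homeo_\partial(S^1\times B^3)$, and $\psi=1$ by Theorem~\ref{thm:main}.

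Thus $\mathcal A$ injects into $\pi_0\Homeo(N)$, and hence into $\pi_0\Diff(N)$. Being infinite, it meets every subgroup of finite index nontrivially. Its elements act trivially on $\pi_1N$, so they are homotopic to the identity. Finally, by a theorem of Borel \cite{CR72}, a finite group acting effectively on a closed aspherical manifold with centerless fundamental group injects into the outer automorphism group of that group. So the only homeomorphism of $N$ of finite order that is homotopic to the identity is the identity itself.
\end{proof}

\end{document}
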